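# Self-Duality of Gaussian Multiplicative Chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** The locations and heights of the extreme local maxima of a log-correlated field are described by a Cox process with intensity $Z(dx)\times e^{-\gamma_c y}dy$, where $Z$ is a critical multiplicative chaos. This process is the endpoint of a family indexed by an inverse temperature $\gamma\le\gamma_c$. Fyodorov, Le Doussal and Rosso discovered a symmetry $\gamma\mapsto\gamma_c^2/\gamma$ of this family in exactly solvable examples, and conjectured that it underlies the freezing transition. We prove that the symmetry does not depend on solvability. For every non-degenerate log-correlated Gaussian field in dimension one or two with a smooth covariance remainder, the law of the centred Cox process is an analytic function of $Q=\gamma/2+d/\gamma$ that continues through the critical point. The proof constructs an analytic curve of fixed points of an exact renormalisation map.

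*MSC:* 60G57, 60G70, 82B28, 82B44.

*Keywords:* log-correlated fields, extremal processes, multiplicative chaos, freezing, duality.

## 1. Introduction

Log-correlated random fields share a common extremal structure. For branching Brownian motion (BBM), the particles near the maximum form clusters attached to the atoms of a Cox process [1, 2]. Bovier and Hartung [7] added the location of each particle in the genealogical tree, in parallel with the work of Biskup and Louidor [5, 6] on the planar Gaussian free field. In both models the locations and heights of the cluster maxima converge to a Cox process with intensity
$$Z(dx)\times e^{-\gamma_c y}\,dy,\tag{1.1}$$
where $Z$ is a critical multiplicative chaos. These theorems reduce the macroscopic description of the extremes to the law of (1.1), but they say little about this law.

The known formulas for it were found by deforming it. In dimension $d$ one has $\gamma_c=\sqrt{2d}$. For $\gamma<\gamma_c$, let $Z_\gamma$ be the subcritical chaos, and consider the Cox process with intensity $Z_\gamma(dx)\times e^{-\gamma y}dy$. The location of its highest atom is a sample from the Gibbs measure at inverse temperature $\gamma$. Its height $p_\gamma$ is the free energy plus an independent Gumbel variable. Two principles are believed to govern this family.

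The first is *freezing*: for $\gamma>\gamma_c$, the corresponding laws keep their values at $\gamma_c$ [11, 13, 16]. This is now a theorem for many fields [5, 22]; see also [28].

The second is *duality*. For the free field on the circle, the formula predicted in [16] and proved by Remy [25] gives, up to a shift of $p_\gamma$,
$$\mathbb E\,e^{sp_\gamma}=\Gamma(1-s/\gamma)\,\Gamma(1-s\gamma/2).\tag{1.2}$$
The right side continues analytically through $\gamma_c=\sqrt2$ and is invariant under $\gamma\mapsto\gamma_c^2/\gamma$. Fyodorov, Le Doussal and Rosso [18] noticed this, found the same symmetry on the interval, and proposed that these laws freeze because they are self-dual. This *freezing–duality conjecture* has been used to predict the value and the position of the maximum in several models [17, 18].

The evidence for duality comes from explicit computations [10, 17, 18]. The rigorous instances known to us rest on exact formulas: those for the circle and the interval [25, 26], and the DOZZ formula of Liouville theory [21]. The proofs of freezing make no reference to duality, as is pointed out in [9, 17]. For general fields, $Z_\gamma$ is almost surely analytic in $\gamma$ in a complex region that narrows to a point at $\gamma_c$ [19, 20], and $Z_\gamma/(\gamma_c-\gamma)$ converges as $\gamma\uparrow\gamma_c$ [24]. For BBM, the fluctuations in this limit are studied in [12].

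In this paper we prove duality for general log-correlated Gaussian fields in dimensions one and two. It holds for the whole Cox process, locations included.

The mechanism is as follows. Zooming in by a fixed factor transforms the Cox process by a rule that depends on $\gamma$ only through the velocity $Q=\gamma/2+d/\gamma$, and $Q$ is self-dual. For BBM, the fixed points of this rule are the F-KPP travelling waves, which solve an ordinary differential equation that is analytic in the velocity. In Euclidean space that equation is only an approximation [11]. We replace it by an exact map on a Banach space, and show that the fixed point depends analytically on $Q$, with a radius of convergence that does not shrink as $\gamma\uparrow\gamma_c$.

The polymers, regulators and small sets that we use come from the renormalisation group method of Brydges and coauthors; see [8]. That method usually perturbs a Gaussian fixed point. Here we expand around the chaos itself, and we control the linearised map by a counting argument for the Cox process.

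Section 2 defines the fields and their Cox processes, and Section 3 states the results. Section 4 collects properties of a decomposition into scales. Section 5 introduces the renormalisation map, and Section 6 studies its linearisation. The main results are proved in Section 7.

## 2. The Cox processes

Let $d\in\{1,2\}$, $\gamma_c=\sqrt{2d}$ and
$$Q(\gamma)=\frac\gamma2+\frac d\gamma=Q(2d/\gamma).$$
The function $Q$ is a decreasing bijection from $(0,\gamma_c]$ onto $[\gamma_c,\infty)$.

Let $X$ be a centred Gaussian field on an open set $O\subset\mathbb R^d$ with covariance
$$\mathbb E\,X(x)X(y)=-\log|x-y|+g(x,y),\qquad g\in C^\infty(O\times O).\tag{2.1}$$
We assume that $X$ is *non-degenerate*: $\operatorname{Var}X(f)>0$ for every non-zero real $f\in H^{-d/2}$ with compact support in $O$. Examples are the Dirichlet free field in a bounded planar domain, its restriction to any smooth open arc, and their sums with independent smooth Gaussian fields.

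Fix a bounded connected Lipschitz domain $D$ with $\overline D\subset O$, and a real potential $v\in C^\infty(O)$. For $\gamma<\gamma_c$, let $M^X_\gamma$ be the mean-one chaos of $X$, and put
$$Z_\gamma(dx)=e^{\gamma v(x)+\gamma^2g(x,x)/2}\,M^X_\gamma(dx).$$
Up to a constant, this is the limit of $\delta^{\gamma^2/2}e^{\gamma(X_\delta+v)}dx$, where $X_\delta$ is a mollification of $X$.

We use the standard facts that subcritical chaos does not depend on the regularisation, has full support, has positive moments of all orders below $2d/\gamma^2$, and satisfies Kahane's convexity inequality [27]. We also use the following theorem [24, Theorem 3.1]: if $g\in H^s_{\rm loc}$ for some $s>d$, then
$$M^X_\gamma/(\gamma_c-\gamma)\to2M'\quad\text{weakly in probability, as }\gamma\uparrow\gamma_c.\tag{2.2}$$
Here $M'$ is the critical chaos [14, 24]. It has full support and does not charge a given Lebesgue null set. We define $Z_{\gamma_c}$ with $M'$ in place of $M^X_\gamma$.

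For $0<\gamma\le\gamma_c$, let $\Pi_\gamma$ be the Cox process on $D\times\mathbb R$ with intensity
$$c_\gamma Z_\gamma(dx)\times\gamma e^{-\gamma y}\,dy.$$
Denote its highest atom by $(q_\gamma,p_\gamma)$. The constant $c_\gamma$ only fixes the origin of the heights. We choose it so that $p_\gamma$ has median zero. For the free field, $\Pi_{\gamma_c}$ is the limiting process of extreme local maxima of [5, 6], restricted to $D$.

The probability that no atom lies above the graph of $-h$ is
$$F_\gamma(h)=\mathbb E\exp\Big(-c_\gamma\int_De^{\gamma h}\,dZ_\gamma\Big).\tag{2.3}$$
These numbers, for real $h\in C^\infty(\mathbb R^d)$, determine the laws of $\Pi_\gamma$ and of $c_\gamma Z_\gamma|_D$.

## 3. The duality result

Call a function on $(0,\gamma_c]$ *self-dual* if it has a real-analytic extension to $(0,\infty)$ that is invariant under $\gamma\mapsto2d/\gamma$. Since $Q=\gamma_c\cosh\log(\gamma/\gamma_c)$, this is the same as being a holomorphic function of $Q$ near the closed half-line $[\gamma_c,\infty)$.

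**Theorem 3.1.** *There is a complex neighbourhood $\mathcal O$ of $[\gamma_c,\infty)$ such that, for every real $h\in C^\infty(\mathbb R^d)$, there is a holomorphic function $\mathcal F(\cdot,h)$ on $\mathcal O$ with*
$$F_\gamma(h)=\mathcal F(Q(\gamma),h),\qquad 0<\gamma\le\gamma_c.$$
*In particular, $\gamma\mapsto F_\gamma(h)$ is self-dual.*

The observables considered in [17, 18] inherit this property.

**Corollary 3.2.** *For all smooth $f$ and integers $k\ge0$, the function $\gamma\mapsto\mathbb E[f(q_\gamma)p_\gamma^k]$ is self-dual. In particular, so are the averaged Gibbs measure*
$$\mathbb E\Big[\frac1{Z_\gamma(D)}\int_Df\,dZ_\gamma\Big]$$
*and, for $k\ge2$, the functions*
$$\mathrm{Cum}_k\big(\gamma^{-1}\log Z_\gamma(D)\big)+(k-1)!\,\zeta(k)\,\gamma^{-k},$$
*where $\mathrm{Cum}_k$ is the $k$-th cumulant.*

*Remark.* All odd derivatives in $\log\gamma$ of a self-dual function vanish at $\gamma_c$. This gives infinitely many identities that hold for every field, domain and potential. For instance,
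$$\frac{d}{d\gamma}\operatorname{Var}\big(\gamma^{-1}\log Z_\gamma(D)\big)\Big|_{\gamma=\gamma_c-}=\frac{\pi^2}{3\gamma_c^3}.$$
Likewise, the averaged Gibbs measure is a convergent power series in $\log^2(\gamma/\gamma_c)$. Its constant term is the law of the location $q_{\gamma_c}$ of the maximum.

*Remark.* The theorem concerns analytic continuation, and so differs from the construction of atomic dual measures in [4]. It is false if $Z_\gamma$ is replaced by Lebesgue measure, as in the random energy model. For $d=2$ it continues the Laplace functional of the Liouville measure through the value $25$ of the central charge $1+6Q^2$. We do not determine the largest possible $\mathcal O$, and we do not claim that every self-dual observable freezes. The restriction $d\le2$ comes from Lemma 4.3.

## 4. Properties of the scale decomposition

Distances between sets are taken in the supremum norm, and $\Omega^r$ is the closed $r$-neighbourhood of $\Omega$. Let $\rho=1/10$ and $\varphi(x)=c(\rho^2-|x|^2)_+^{10}$, with $\int\varphi^2=1$. For a white noise $W$ on $\mathbb R^d\times(0,\infty)$, put
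$$X^*_t(x)=\int_0^t\!\!\int e^{ds/2}\varphi(e^s(x-y))\,W(dy,ds).\tag{4.1}$$
The field $X^*=X_\infty^*$ is log-correlated and (2.2) applies to it. Let $M_\gamma$ be its mean-one chaos, and put $\mu_\gamma=M_\gamma/(\gamma_c-\gamma)$. The restrictions of $X_t^*$ and $\mu_\gamma$ to $\Omega$ depend only on the noise over $\Omega^\rho$.

The first lemma reduces the problem to $X^*$. It is a variant of the decompositions in [3, 20].

**Lemma 4.1.** *After a sufficiently large dilation of space, $X+v$ has on $D^3$ the law of $X^*+R$, where $R$ is an independent Gaussian field with $C^3$ paths. Hence, on $D$, $Z_\gamma$ has the law of a deterministic multiple of $e^{\gamma R}\mu_\gamma$.*

*Proof.* Put $\omega(dk)=|k|^{-d}dk/|S^{d-1}|$ and $u(r)=(2\pi)^{-d}\int_{|k|<r}|\hat\varphi|^2$. The field $X^*(e^T\cdot)$ has spectral measure $u(e^{-T}|k|)\,\omega(dk)$. Since $\hat\varphi$ is a Bessel function divided by a power, $1-u(r)\asymp(1+r)^{-21}$.

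The function $-\log|x|-\int_{|k|>1}e^{ikx}\omega(dk)$ is smooth. So the difference of the covariance forms of $X$ and $X^*(e^T\cdot)$ is
$$\Gamma_T(f)=\tilde g(f,f)+\int_{|k|>1}|\hat f|^2\big(1-u(e^{-T}|k|)\big)d\omega-\int_{|k|\le1}|\hat f|^2u(e^{-T}|k|)\,d\omega,$$
with a smooth kernel $\tilde g$. We claim that, for large $T$, this form is non-negative on functions supported in a fixed compact neighbourhood of $\overline D$ in $O$.

Otherwise $\Gamma_T(f_T)<0$ along a sequence $T\to\infty$. Normalise $f_T$ in $H^{-s-1}$, where $2s=d+21$. The first term is bounded and the third tends to zero, so the second is bounded. Thus $f_T$ is bounded in $H^{-s}$, and a subsequence converges in $H^{-s-1}$ to some $f\ne0$. Fatou's lemma gives $f\in H^{-d/2}$ and $\operatorname{Var}X(f)\le0$, a contradiction.

The kernel of $\Gamma_T$ is $C^{20}$, so it is the covariance of a field with $C^3$ paths. Add $v$ and dilate by $e^T$. The last assertion holds because $g(x,x)-\operatorname{Var}R(x)$ is constant. ∎

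A dilation does not affect our statements. We assume from now on that it has been made, and that $\operatorname{diam}D\ge2$.

For $\ell\ge e$, put $\tau=\log\ell$ and $\xi=X^*_\tau$. The noise after time $\tau$, transported by $(y,s)\mapsto(\ell y,s-\tau)$ and normalised, is a copy $W^+$ of $W$ that is independent of $\xi$. Write $Q=Q(\gamma)$ and
$$h^+(x)=h(x/\ell)+\xi(x/\ell)-Q\tau,\qquad\lambda(z)=d+z^2/2-Qz.\tag{4.2}$$
The zeros of $\lambda$ are $\gamma$ and $2d/\gamma$. If $\mu^+_\gamma$ is built from $W^+$, then
$$\int_\Omega e^{\gamma h}d\mu_\gamma=\int_{\ell\Omega}e^{\gamma h^+}d\mu_\gamma^+.\tag{4.3}$$

The field $\xi(\cdot/\ell)$ has covariance $\int_0^\tau\varphi*\varphi(e^{-s}x)\,ds$. Its derivatives of orders one to three therefore have variances bounded uniformly in $\ell$. Tilting the law by $e^{\beta\xi(x)}$ shifts these derivatives by deterministic functions that are also bounded uniformly in $\ell$.

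The next proof adapts arguments for multiplicative cascades [15, 23].

**Lemma 4.2.** *For every cube $B$, every $p\in(-\infty,1)$ and every $\gamma_->0$, the moment $\mathbb E\mu_\gamma(B)^p$ is bounded for $\gamma\in[\gamma_-,\gamma_c)$.*

*Proof.* The variables $\mu_\gamma(B)$ are tight in $(0,\infty)$. Near $\gamma_c$ this follows from (2.2), and elsewhere from the inequalities of Markov and Kahane.

Place $N\asymp\ell^d$ translates $B_i$ of $B$ in $\ell B$, at mutual distance at least $1$. By (4.3), $\mu_\gamma(B)\ge\sum_ia_i\mu_i$, where
$$a_i=\exp\big(\gamma\min_{B_i/\ell}\xi-\gamma Q\tau\big)$$
and the $\mu_i$ are i.i.d. copies of $\mu_\gamma(B)$, independent of the $a_i$.

Let $0<p<1$. We have $\mathbb E\sum a_i\le1$. Tilting gives $\mathbb E\sum a_i^p\ge c\ell^{\lambda(p\gamma)}\ge c\ell^{d(1-p)^2}$. So we can fix $\ell$ and $b>0$, independently of $\gamma$, such that
$$\mathbb E\sum_i a_i^p\mathbf 1_{\{b\le a_i\le1/2\}}\ge2.$$
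Put $u(s)=1-\mathbb Ee^{-s\mu_\gamma(B)}$. By tightness, $u(s_0)\le1/N$ for some $s_0>0$ independent of $\gamma$. For $s\le s_0$ we obtain
$$u(s)\ge\tfrac12\,\mathbb E\sum_iu(sa_i)\mathbf 1_{\{b\le a_i\le1/2\}}.$$
Hence $u(sa)\le a^pu(s)$ for some $a\in[b,1/2]$. Iteration and monotonicity give $u(s)\le Cs^p$. This bounds all positive moments of order less than $p$.

For negative moments, put $\zeta=\min(L,1/\mu_\gamma(B))$. Since $\mu_\gamma(B)\ge\min(a_1,a_2)\max(\mu_1,\mu_2)$, we have, for $q,s>0$,
$$\mathbb E\zeta^q\le C_q\big(s^q+\mathbb P(\zeta>s)\,\mathbb E\zeta^q\big).$$
By tightness we can choose $s$ with $C_q\mathbb P(\zeta>s)\le1/2$. Now let $L\to\infty$. ∎

We next describe the geometry of one step. From now on $\ell\ge256$ is an integer, and $D_n=\ell^nD$. Since $D$ is connected and Lipschitz, there is $r_0>0$ such that, for all $n\geq0$ and $x\in D_n$,
$$D_n\cap\{x\}^{1/2}\text{ contains two cubes of side }r_0\text{ at distance at least }3\rho.\tag{4.4}$$

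A *block* is a closed unit cube with vertices in $\mathbb Z^d$. If $Y$ is a finite union of blocks, then $|Y|$ is their number and $Y^*=Y^1$. A *polymer* is a connected finite union of blocks. It is *small* if it has at most $64$ blocks, and *large* otherwise. Put $\nu(V)=(|V|-64)_+$.

Let $\pi Y$ be the union of the blocks at distance less than $1-1/\ell$ from $Y/\ell$. This distance is chosen so that
$$\pi(B^*)=\widehat B^{\,*},\qquad\text{where }\widehat B\text{ is the block containing }B/\ell.\tag{4.5}$$
A polymer $V$ is covered by a walk through at most $2|V|$ blocks. Cutting the walk into pieces of $\ell$ blocks gives
$$|\pi V|\le16+|V|/4,\qquad\text{and }|\pi V|\le16\text{ if }V\text{ is small}.\tag{4.6}$$

A constant can be added to $\xi$ locally. Let $\eta=\eta_Y$ be the multiple of $W((Y/\ell)^\rho\times(0,1))$ for which $\chi(x)=\mathbb E[\eta\,\xi(x)]$ equals $1$ on $Y/\ell$, with $\eta=0$ if $Y=\emptyset$. Then $0\le\chi\le1$ and $\mathbb E\eta^2\le C|\pi Y|$. The Cameron–Martin formula reads
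$$\mathbb E\,\Phi(\xi+c\chi)=\mathbb E\big[e^{c\eta-c^2\mathbb E\eta^2/2}\,\Phi(\xi)\big],\qquad c\in\mathbb R.\tag{4.7}$$

Finally, for complex $h\in C^3$ put
$$m(Y,h)=\max_Y\operatorname{Re}h,\qquad[h]_Y^2=\sum_{j=1}^3\int_Y|\nabla^jh|^2,\qquad G(Y,h)=e^{\kappa[h]_Y^2}.$$
Sobolev's inequality on each block gives $\max_Y|\nabla h|\le C[h]_Y$.

**Lemma 4.3.** *There is $\kappa_0>0$ such that the following holds for $0<\kappa\le\kappa_0$ and all large $\ell$. Let $U\supset\pi Y$ be a finite union of blocks, and put $\xi_U=\max_U|\xi|$.*

*(a) We have*
$$\mathbb E\big[G(Y,h^+)e^{|\eta|+10\xi_U}\big]\le C_\ell^{|U|}G(U,h).$$
*If $Y$ is a small polymer, $G(U,h)$ can be replaced by $G(U,h)^{1/2}$.*

*(b) If $Y$ is a small polymer and $0\le\beta\le5$, then $[h(\cdot/\ell)]_Y\le C[h]_U/\ell$ and*
$$\mathbb E\big[G(Y,h^+)e^{|\eta|+\beta m(Y,h^+)}\big]\le C\ell^{\lambda(\beta)-d}\exp\big(\beta m(Y/\ell,h)+2\kappa[h(\cdot/\ell)]_Y^2\big),$$
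*with $C$ independent of $\ell$.*

*Proof.* Write $\tilde\xi=\xi(\cdot/\ell)$. For $1\le j\le3$, the covariance operator of $\nabla^j\tilde\xi$ on $L^2$ has norm at most
$$\sup_k\int_0^\infty e^{ds}|k|^{2j}|\hat\varphi(e^sk)|^2ds\le\int_0^\infty r^{2j-1}|\hat\varphi(r)|^2dr<\infty,$$
because $d\le2j$. Its trace per block is also bounded uniformly in $\ell$. So for small $\kappa_0$ and every finite union of blocks $Y'$,
$$\mathbb E\exp\big(16\kappa_0[\tilde\xi]^2_{Y'}\big)\le2^{|Y'|}.\tag{4.8}$$

Let $Y$ be small. The bound on $[h(\cdot/\ell)]_Y$ follows from Sobolev's inequality for $j=1$, and from scaling for $j\ge2$. Moreover $[h^+]_Y^2\le2[h(\cdot/\ell)]_Y^2+2[\tilde\xi]_Y^2$, and for $x\in Y/\ell$,
$$m(Y,h^+)\le m(Y/\ell,h)+\xi(x)-Q\tau+C[\tilde\xi]_Y.$$
Tilting by $e^{\beta\xi(x)}$ and using (4.8) proves (b). The second statement of (a) follows from (4.8) and Hölder's inequality.

For general $Y$, choose a smooth $\vartheta$ with $\mathbf 1_{Y/\ell}\le\vartheta\le\mathbf 1_U$ and derivatives bounded by absolute constants. Since $1-\vartheta\ge0$, we have $|\nabla\vartheta|^2\le C(1-\vartheta)$. Put $f=\operatorname{div}(\vartheta\nabla\operatorname{Re}h)$. Scaling and integration by parts give
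$$[h^+]_Y^2\le\int\vartheta|\nabla h|^2+\frac12\sum_{j=2}^3\int_U|\nabla^jh|^2-2\ell^{d-2}\int\xi f+2[\tilde\xi]^2_{\ell U}.$$
The covariance operator of $\xi$ is bounded uniformly in $\ell$. Therefore
$$\operatorname{Var}\int\xi f\le C\int_U\big((1-\vartheta)|\nabla h|^2+|\nabla^2h|^2\big).$$
If $C\kappa_0$ is small, the Cauchy–Schwarz inequality and (4.8) yield $\|G(Y,h^+)\|_{L^2}\le C_\ell^{|U|}G(U,h)$. The $L^2$ norm of $e^{|\eta|+10\xi_U}$ is at most $C_\ell^{|U|}$. This proves (a). ∎

Let $\Lambda_n$ be the union of the sets $B^*$ over all blocks $B$ that meet $D_n$. By Fernique's theorem we can fix $\kappa\le\kappa_0$ so that
$$\mathbb E\exp\big(2\kappa[R]^2_{\Lambda_0}\big)<\infty.\tag{4.9}$$

## 5. The renormalisation map

Fix $\gamma_0\in(0,\gamma_c]$. We expand around a subcritical value $\gamma$. If $\gamma_0<\gamma_c$, we take $\gamma=\gamma_0$. If $\gamma_0=\gamma_c$, then $\gamma$ is any number below and sufficiently close to $\gamma_c$. In that case **all constants in Sections 5 and 6 are uniform in $\gamma$**.

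The integer $\ell$ is chosen in Lemma 6.1, depending only on $\kappa$ and $D$. A large constant $A$ is then chosen in Proposition 5.2.

For $Q=Q(\gamma_0)$ we have $\operatorname{Re}\lambda(\gamma_0+iy)=-y^2/2$. So we can fix $0<\theta\le\min(\gamma_0/3,1/4)$ such that $\gamma_0$ is the only zero of $1-\ell^{\lambda(z)}$ in the strip $|\operatorname{Re}z-\gamma_0|\le2\theta$. For $Q$ near $Q(\gamma_0)$, the zeros in this strip lie near $\gamma_0$ and are zeros of $\lambda$. Put
$$\alpha=\gamma_0-\theta,\qquad\alpha'=\gamma_0+\theta.$$
We may assume that $\lambda<1/4$ on $[\alpha,\alpha']$ and that $\gamma\ge\gamma_0-\theta/2$.

The *background* at level $n$ is
$$I_n(\Omega,h)=\exp\Big(-\int_{\Omega\cap D_n}e^{\gamma h}d\mu_\gamma\Big).$$
If $|\operatorname{Im}h|\le1/2$, then
$$|I_n(\Omega,h)|\le\bar I_n(\Omega,h):=\exp\Big(-\frac12\int_{\Omega\cap D_n}e^{\gamma\operatorname{Re}h}d\mu_\gamma\Big)\le1.\tag{5.1}$$
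By Lemma 4.2, for every block $B$,
$$\mathbb E\min\Big(1,\int_Be^{\gamma\operatorname{Re}h}d\mu_\gamma\Big)\le Ce^{\beta m(B,h)},\qquad0\le\beta\le\alpha.\tag{5.2}$$

Let $\mathcal P_n$ be the set of polymers in $\Lambda_n$ that meet $D_n$. By (4.5), $\pi$ maps $\mathcal P_{n+1}$ into $\mathcal P_n$. An *activity* $K$ is a family of bounded random variables $K_n(V,h)$, with $n\geq0$, $V\in\mathcal P_n$, $h\in C^3$ and $|\operatorname{Im}h|<1/4$ on $V$, that has the following properties.

* $K_n(V,h)$ depends only on $h|_V$ and on the noise over $V^\rho$. It is holomorphic in $h$ as an element of $L^\infty$.
* For *inner* polymers, that is, for $V\subset D_n$, it does not depend on $n$ and is invariant under simultaneous integer translations of $V$, $h$ and $W$.

We usually omit the level $n$. For $0\le\beta\le5$, put
$$w_\beta(V,h)=A^{-\nu(V)}G(V,h)\,e^{\beta m(V,h)},$$
$$\|K\|_\beta=\sup_{n,V,h}\frac{\|K_n(V,h)\|_{L^\infty}}{w_\beta(V,h)},\qquad|K|_\beta=\sup_{n,V,h}\frac{\|K_n(V,h)\|_{L^1}}{w_\beta(V,h)}.$$
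Denote the corresponding Banach spaces by $\mathcal B_\beta$ and $\mathcal B_\beta^1$; in the second, activities are $L^1$-valued. Put $\widehat{\mathcal B}_\beta=\mathcal B_0\cap\mathcal B_\beta$, with the larger of the two norms.

An activity defines the functional
$$\mathcal Z_n(K,h)=\mathbb E\sum_YK(Y,h)\,I_n(Y^c,h).\tag{5.3}$$
The finite sum runs over the unions of blocks $Y$ whose components belong to $\mathcal P_n$, including $Y=\emptyset$. The factor $K(Y,h)$ is the product over the components.

We now integrate out one scale. Let $I'$ be a second background, defined like $I$ with a function $\psi(h)$ in place of $e^{\gamma h}$, where $\operatorname{Re}\psi\ge0$. Let $\mathcal Z'$ be the corresponding functional. Put $J(B,h)=I'(B,h)-I(B,h)$ and $J^S=\prod_{B\subset S}J(B,\cdot)$.

Write $(S,Y)\to U$ if the following conditions hold:

* $Y$ occurs in (5.3) at level $n+1$;
* $S$ is a union of blocks that meet $D_{n+1}$ and are not blocks of $Y$;
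* $\pi(S^*\cup Y)=U$.

Let $\mathbb E_U$ be the conditional expectation given the noise over $(U^c)^\rho$. For $U\in\mathcal P_n$ define
$$K'_n(U,h)=\sum_{(S,Y)\to U}\mathbb E_U\Big[K(Y,h^+)\,J^S(h^+)\,I\big(\ell U\setminus(S\cup Y),h^+\big)\Big].\tag{5.4}$$
Here and below, factors with argument $h^+$ are taken at level $n+1$ and with the noise $W^+$.

**Lemma 5.1.** *For $K\in\mathcal B_0$ we have $\mathcal Z_n(K',h)=\mathbb E\,\mathcal Z'_{n+1}(K,h^+)$.*

*Proof.* On the right, expand $I'=I+J$ in each block outside $Y$. Group the terms according to $\widetilde Y=\pi(S^*\cup Y)$. By (4.3), the factors outside $\ell\widetilde Y$ give $I_n(\widetilde Y^c,h)$. The remaining sum factorises over the components $U$ of $\widetilde Y$. All factors not belonging to $U$ depend only on the noise over $(U^c)^\rho$. So we may apply $\mathbb E_U$ to the factor of $U$, one component after another. Integrability follows from Lemma 4.3(a). ∎

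For real $\varepsilon$, let $\mathcal R_\varepsilon K$ be (5.4) applied to the activity $K(V,h-\varepsilon)$ and the background $I'(\Omega,h)=I(\Omega,h-\varepsilon)$. Then
$$\mathcal Z_n(\mathcal R_\varepsilon K,h)=\mathbb E\,\mathcal Z_{n+1}(K,h^+-\varepsilon).\tag{5.5}$$
Thus $\mathcal R_\varepsilon$ is one step at velocity $Q+\varepsilon/\tau$. By (4.7), its terms can be written as
$$\mathbb E_U\Big[e^{-\varepsilon\eta-\varepsilon^2\mathbb E\eta^2/2}K(Y,h^+)\,J^S(\tilde h)\,I\big(\ell U\setminus(S\cup Y),\tilde h\big)\Big],\qquad\tilde h=(h+\varepsilon\chi)^+.\tag{5.6}$$
This expression makes sense for complex $|\varepsilon|\le1/8$, and we take it as the definition there.

We have $\mathcal R_00=0$. The derivative $T$ of $\mathcal R_0$ at $0$, and its free version $T^0$, are
$$TK(U,h)=\sum_{\pi V=U}\mathbb E_U\big[K(V,h^+)I(\ell U\setminus V,h^+)\big],\qquad T^0K(U,h)=\sum_{\pi V=U}\mathbb EK(V,h^+).$$
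For real $\varepsilon$, put $T^0_\varepsilon K(U,h)=T^0K(U,h-\varepsilon)$.

**Proposition 5.2.** *If $A$ is large, there are $r,C>0$ with the following properties.*

*(a) The map $(\varepsilon,K)\mapsto\mathcal R_\varepsilon K$ is holomorphic from the ball of radius $r$ in $\mathbb C\times\widehat{\mathcal B}_\alpha$ into $\widehat{\mathcal B}_\alpha$, and bounded by $C$.*

*(b) The same holds for $\mathcal B_0$. On the ball in $\mathbb C\times\mathcal B_0$, the derivative in $K$ is a bounded holomorphic function with values in the operators from $\mathcal B^1_\beta$ to $\mathcal B_\beta$, for each $\beta\in[0,5]$.*

*(c) For $(\varepsilon,K)$ as in (a), with $\varepsilon$ real, and $\alpha\le\beta\le2\alpha$,*
$$|\mathcal R_\varepsilon K-\mathcal R_\varepsilon0-T^0_\varepsilon K|_\beta\le C\|K\|_{\widehat{\mathcal B}_\alpha}.$$

*(d) If $0\le\beta'\le\alpha$ and $\beta+\beta'\le5$, then $|(T-T^0)K|_{\beta+\beta'}\le C\|K\|_\beta$.*

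*Proof.* There are at most $3^{\ell^d|U|}$ pairs $(S,Y)\to U$. By (4.6), each satisfies $2|U|\le18|S|+\sum_V(64+\nu(V))$, where $V$ runs over the components of $Y$. If $V$ is large and $U=\pi V$, then $|U|\le33\nu(V)$ and $\nu(U)\le\nu(V)/2$. Given $C_1$, we therefore have, for large $A$,
$$\sum_{(S,Y)\to U}C_1^{|U|}A^{-18|S|}\prod_VA^{-64-\nu(V)}\le A^{-|U|},\tag{5.7}$$
$$\sum_{V\text{ large},\ \pi V=U}C_1^{|U|}A^{-\nu(V)}\le\tfrac14A^{-\nu(U)}.\tag{5.8}$$

Consider a term (5.6). By (5.1),
$$|J(B,\tilde h)|\le C|\varepsilon|\min\Big(1,\int_Be^{\gamma\operatorname{Re}h^+}d\mu_\gamma^+\Big).\tag{5.9}$$
Once $|I|$ is bounded by $1$, the integrand is independent of the noise over $(U^c)^\rho$. We may then replace $\mathbb E_U$ by $\mathbb E$.

Bound each factor $K$ by $rw_0$ and each factor $J$ by $Cr$. By Lemma 4.3(a), the term is at most
$$C_1^{|U|}G(U,h)\,(Cr)^{|S|}\prod_VrA^{-\nu(V)},$$
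where $C_1$ does not depend on $A$. Enlarge $C_1$ so that it also absorbs a factor $(\ell^d|U|)^2$, and fix $A$ accordingly. For small $r$, (5.7) gives $\|\mathcal R_\varepsilon K\|_0\le1$.

For the other bounds we treat one or two factors differently, after conditioning on the noise up to time $\tau$. This changes the sum by at most a constant factor. Each special factor contributes an exponential of $m(\ell U,h^+)\le m(U,h)+\xi_U$, and Lemma 4.3(a) absorbs the part containing $\xi_U$.

* For (a), bound one factor $K$ by $rw_\alpha$. If $Y=\emptyset$, apply (5.9) and (5.2) to one factor $J$.
* For (b), integrate the differentiated factor over $W^+$ and use its norm $|\cdot|_\beta$.
* For (c), every term has one factor $K$, which we bound in $\|\cdot\|_\alpha$. It also has a second factor, which is $K$, $J$ or $I-1$. This factor contributes the exponent $\beta-\alpha$, by (5.2) in the last two cases.
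* For (d), apply (5.2) to the factor $I-1$.

Each term is polynomial in $K$ and holomorphic in $(\varepsilon,h)$. Together with the bounds, this gives holomorphy in norm. If $U$ is inner, so are all the polymers contributing to it. Hence the invariance required of an activity is preserved. ∎

## 6. The linearised map

We show that $1-T$ has a bounded right inverse. Where $h$ is very negative, $T$ is close to $T^0$, so we begin with the free operator.

For $\psi$ holomorphic on $|\operatorname{Im}c|<1/4$, define an activity by
$$\mathcal L\psi(B^*,h)=\int_{B\cap D_n}\psi(h(x))\,dx,$$
with $\mathcal L\psi=0$ on polymers not of the form $B^*$. By (4.5),
$$T^0\mathcal L=\mathcal LP,\qquad P\psi(c)=\ell^d\,\mathbb E\,\psi(c+\xi(0)-Q\tau).\tag{6.1}$$
With $e_z(c)=e^{zc}$, we have $Pe_z=\ell^{\lambda(z)}e_z$. The next lemma shows that $T^0$ reduces to $P$ up to a contraction.

**Lemma 6.1.** *If $\ell$ is large, the following holds for every value $Q>0$ in (4.2) and every $\beta\in[0,5]$ with $\lambda(\beta)\le1/4$. There is a linear decomposition $T^0K=\mathcal L\psi_K+\mathcal EK$, not depending on $\beta$, such that*
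$$|\psi_K(c)|\le C_\ell|K|_\beta\,e^{\beta\operatorname{Re}c},\qquad\|\mathcal EK\|_\beta\le\tfrac12|K|_\beta.$$
*Moreover, pointwise,*
$$T^0w_\beta\le\tfrac12w_\beta+C_\ell\,\mathcal L|e_\beta|.\tag{6.2}$$

*Proof.* Let $|K|_\beta\le1$. Put $\psi_K(c)=\ell^d\sum_V\mathbb EK(V,c^+)$, where $V$ runs over inner representatives of the translation classes of small polymers. Lemma 4.3(b) bounds $\psi_K$. By (5.8), large polymers contribute at most $w_\beta/4$ to $T^0K$.

Let $B_V$ be the lexicographically first block of $V$. It remains to compare
$$\sum_{V\text{ small},\ \pi V=U}\mathbb EK(V,h^+)\tag{6.3}$$
with $\mathcal L\psi_K(U,h)$. For $U=B^*$, stationarity shows that the latter equals
$$\sum_{V\text{ small}}\ell^d\int_{(B_V/\ell)\cap B\cap D_n}\mathbb EK\big(V,h(x)^+\big)\,dx.\tag{6.4}$$
In (6.4), $K$ takes its inner values and $h(x)$ is viewed as a constant function. Both sums have $O(\ell^d)$ terms. The constants in the rest of the proof do not depend on $\ell$.

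If $[h]_U\ge\log\ell$, Lemma 4.3(b) bounds both sums by $C\ell^{1/4}e^{-\kappa(\log\ell)^2/2}w_\beta(U,h)$. So suppose that $[h]_U<\log\ell$.

Call $V$ *good* if $V/\ell$ lies in $D_n$, at distance more than $1/\ell$ from all block boundaries. The good polymers in the two sums are the same. Since $D$ is Lipschitz, there are $O(\ell^{d-1})$ others. By Lemma 4.3(b), these contribute at most $C\ell^{-3/4}w_\beta(U,h)$.

Let $V$ be good and $x\in B_V/\ell$. Write $h(x)=a+ib$ and $f=h-h(x)$. Both $\max_{V/\ell}|f|$ and $[f(\cdot/\ell)]_V$ are at most $C(\log\ell)/\ell$. Hence
$$\Phi(z)=\mathbb E\big[e^{ib\eta+b^2\mathbb E\eta^2/2}K\big(V,(a+zf)^+\big)\big],\qquad\eta=\eta_V,$$
is holomorphic for $|z|\le\ell^{1/2}$. By Lemma 4.3(b), it is bounded there by $C\ell^{1/4-d}e^{\beta a}$.

By (4.7) and the identity theorem, $\Phi(0)=\mathbb EK(V,h(x)^+)$ and $\Phi(1)=\mathbb EK(V,h^+)$. The Schwarz lemma shows that the good terms of (6.3) and (6.4) differ in total by at most $C\ell^{-1/4}w_\beta(U,h)$. For large $\ell$, the errors from small polymers add up to at most $w_\beta/4$.

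The proof of (6.2) is the same, except that a good term is bounded directly by $C\ell^{1/4-d}|e_\beta(h(x))|$. ∎

Let $\bar T$ be the positive operator defined like $T$, with $\bar I$ in place of $I$. Then $|TK|\le\bar T|K|$. Write $\bar T=\bar T_s+\bar T_l$, according to whether $V$ is small or large. Let $\mathcal G$ be the set of polymers $\pi V$ with $V$ small.

**Lemma 6.2.** *For $0\le\beta\le5$,*
$$\bar T_lw_\beta\le\tfrac14w_\beta,\qquad\bar T_sw_\beta\le C\min(1,e^{\beta m})\,G^{3/4}\,\mathbf 1_{\mathcal G}.$$

*Proof.* The first bound follows from (5.8). Lemma 4.3(a) gives $\bar T_sw_\beta\le Ce^{\beta m}G^{1/2}$.

To remove the factor $e^{\beta m}$, let $V$ be small and $U=\pi V$. Apply (4.4) at a point of $(V/\ell)\cap D_n$. One of the two cubes, say $\mathsf C$, is disjoint from $V/\ell$. It lies at distance more than $2\rho$ from $U^c$, so $\mathbb E_U$ integrates out its noise. We have $\bar I(\ell U\setminus V,h^+)\le\bar I(\ell\mathsf C,h^+)$. The negative moments in Lemma 4.2 give
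$$\mathbb E\big[\bar I(\ell\mathsf C,h^+)\,\big|\,\xi\big]\le C\exp\big(-\beta\min_{\ell\mathsf C}\operatorname{Re}h^+\big).$$
Multiplied by $e^{\beta m(V,h^+)}$, this is at most
$$Ce^{C[h]_U+2\beta\xi_U}\le CG(U,h)^{1/4}e^{10\xi_U}.$$
Lemma 4.3(a) completes the proof. ∎

The next estimate replaces the spectral gap of $T$, which closes at criticality. It rests on the fact that a finite set with at least two points has only one diameter.

**Lemma 6.3.** *We have $\sum_{j\ge0}\bar T^jw_{2\gamma_0}\le C(w_{2\gamma_0}+w_\alpha)$.*

*Proof.* Put
$$f(U,h)=\min(1,e^{2\gamma m(U,h)})\,\mathbf 1_{\{U\in\mathcal G,\ [h]_U\le L\}}.$$
For large $L$, Lemma 6.2 gives $\bar Tw_{2\gamma_0}\le\frac12w_{2\gamma_0}+Cf$. Since $f\le w_\alpha$, it suffices to prove that $\sum_{j\ge1}\bar T^jf\le Cw_\alpha$. This sum vanishes unless $U$ is small.

Fix a small $U\in\mathcal P_n$, and let $h_j$ be the $j$-th iterate of $h\mapsto h^+$. The nested conditional expectations combine to give
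$$\bar T^jf(U,h)=\sum_{\pi^jV=U}\mathbb E_U\big[f(V,h_j)\,\bar I_n(U\setminus\ell^{-j}V,h)\big].\tag{6.5}$$
Let $U^-=U\setminus(U^c)^{2\rho}$. This set contains each $\ell^{-j}V$ in (6.5). Let $\Xi$ be a Cox process on $U^-\cap D_n$ with intensity $\frac12e^{\gamma\operatorname{Re}h}\mu_\gamma$.

By (4.4), each $V\in\mathcal G$ at level $n+j$ contains two cubes $\mathsf C_1,\mathsf C_2\subset D_{n+j}$ of side $r_0$, at distance at least $3\rho$. Define
$$\mathcal A(j,V)=\{\ell^j\Xi\text{ meets }\mathsf C_1\}\cap\{\ell^j\Xi\text{ meets }\mathsf C_2\}\cap\{\ell^j\Xi\subset V^*\}.$$
Given the noise up to time $j\tau$, these three events are independent. If $[h_j]_V\le L$, then by (4.3) and Lemma 4.2 each of the first two has conditional probability at least $c\min(1,e^{\gamma m(V,h_j)})$. The conditional probability of the third is the conditional mean of $\bar I_n(U^-\setminus\ell^{-j}V^*,h)$. This variable dominates the background in (6.5) and is independent of the noise over $(U^c)^\rho$. Hence each term of (6.5) is at most $C\,\mathbb P(\mathcal A(j,V))$.

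On $\mathcal A(j,V)$, the diameter of $\Xi$ lies between $3\rho\ell^{-j}$ and $66\ell^{-j}$, and $V^*$ contains $\ell^j\Xi$. So only boundedly many of these events can occur at once. By (5.2),
$$\sum_{j\ge1}\bar T^jf(U,h)\le C\,\mathbb P(\Xi\ne\emptyset)\le Ce^{\alpha m(U,h)}.\qquad∎$$

**Proposition 6.4.** *The operator $1-T$ has a right inverse $\mathcal S$ on $\widehat{\mathcal B}_\alpha$, with $\|\mathcal S\|\le C$.*

*Proof.* Let $\beta\in\{\alpha,\alpha'\}$. The symbol $1-\ell^{\lambda(z)}$ has no zero on the line $\operatorname{Re}z=\beta$. By Wiener's lemma, $1-P$ is invertible on functions that are $O(|e_\beta|)$. The inverse is a convolution, so it preserves holomorphy. It is uniformly bounded for $Q$ near $Q(\gamma_0)$, because $P$ is norm-continuous in $Q$.

By (6.1) and Lemma 6.1,
$$(1-T^0)\big(K+\mathcal L(1-P)^{-1}\psi_K\big)=(1-\mathcal E)K.$$
Thus $1-T^0$ has a bounded right inverse $\mathcal S_\beta$ on $\mathcal B_\beta$. With $N=T-T^0$,
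$$(1-T)(1+N)\mathcal S_\beta=1-TN\mathcal S_\beta.\tag{6.6}$$

Given $f\in\widehat{\mathcal B}_\alpha$ of norm one, put $f_1=TN\mathcal S_\alpha f$ and $f_2=TN\mathcal S_{\alpha'}f_1$. Since $\alpha'\le2\alpha$ and $\alpha+\alpha'=2\gamma_0$, Proposition 5.2(b) and (d) bound $\|f_1\|_{\alpha'}$ and $\|f_2\|_{2\gamma_0}$. Define
$$K=(1+N)\mathcal S_\alpha f+(1+N)\mathcal S_{\alpha'}f_1+\sum_{j\ge0}T^jf_2.$$
By Lemma 6.3, the series converges absolutely and its partial sums are locally uniformly bounded in $h$. So its sum is an activity, and $|K|\le C(w_\alpha+w_{2\gamma_0})$. By (6.6), $K=f+TK$.

Finally, put $\hat w=\min(w_0,w_\alpha)$. The last identity and Lemma 6.2 give $|K|\le C\hat w+\bar T_l|K|$. Iterating, and using $\bar T_lw_\beta\le w_\beta/4$ for each $\beta$, we obtain $|K|\le C\hat w$. Set $\mathcal Sf=K$. ∎

## 7. Analytic continuation of the Cox processes

The proof of Theorem 3.1 has two parts. We first construct fixed points on a disc of uniform radius. We then identify them with the chaos for small real $\varepsilon$, where no uniformity is needed.

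**Proposition 7.1.** *There are $r_1,C>0$, uniform in $\gamma$, and a holomorphic map $\varepsilon\mapsto K_\varepsilon\in\widehat{\mathcal B}_\alpha$ on $|\varepsilon|<r_1$, such that $\mathcal R_\varepsilon K_\varepsilon=K_\varepsilon$ and $\|K_\varepsilon\|_{\widehat{\mathcal B}_\alpha}\le C|\varepsilon|$. For real $\varepsilon$ and $h$, the values of $K_\varepsilon$ are real.*

*Proof.* We look for $K_\varepsilon=\mathcal Sf$. The equation becomes
$$f=\mathcal R_\varepsilon(\mathcal Sf)-T\mathcal Sf.$$
By Proposition 5.2(a) and Cauchy's estimates, the right side has norm $O(|\varepsilon|+\|f\|^2)$, and its derivative in $f$ is $O(|\varepsilon|+\|f\|)$. The contraction principle applies on a ball of uniform radius. The iterates started at $0$ are holomorphic in $\varepsilon$, and all the operators involved commute with complex conjugation. ∎

In the next two statements $\gamma$ is fixed, and constants may depend on it. Let $\sigma=1/(\gamma_c-\gamma)$ be the mean density of $\mu_\gamma$. Fix $\beta$ with $\gamma<\beta<\min(\gamma_c,\alpha')$, so that $\lambda(\beta)<0$. We write $o_\beta(1)$ for an activity that tends to zero in $|\cdot|_\beta$.

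**Lemma 7.2.** *For real $a,b$, let $\psi(c)=ae^{\gamma c}(1+e^{-c})^b$. Let $K^\psi$ be (5.4) applied to $K=0$ and the background defined by $\psi$. As $(a,b)\to(1,0)$,*
$$\|K^\psi\|_0\to0,\qquad K^\psi=\sigma\mathcal LP(e_\gamma-\psi)+o_\beta(1).$$

*Proof.* Near $(1,0)$ we have $\operatorname{Re}\psi\ge|\psi|/2$ on the strip $|\operatorname{Im}c|<1/4$. For each $L$, the ratio $\psi/e_\gamma$ tends to $1$ uniformly on $\operatorname{Re}c\ge-L$. On $\operatorname{Re}c<-L$, both functions are $O(e^{-\gamma L/2})$. Hence
$$\delta:=\sup_{n,B,h}\mathbb E|J(B,h)|\to0.$$
Any $S$ contains at least $|S|/4$ blocks that do not touch each other. Their factors $J$ are independent given $\xi$. So each term of (5.4) is at most $2^{|S|}\delta^{|S|/4}$, and (5.7) gives $\|K^\psi\|_0\to0$.

Put $H=K^\psi-\sigma\mathcal LP(e_\gamma-\psi)$. Since $|e_\gamma-\psi|\le o(1)(1+|e_\beta|)$, we have $|H|\le o(1)w_\beta$ on $\{m\ge-L\}$ for each $L$. It therefore suffices to find $\beta_1>\beta$ such that $\mathbb E|H|\le Cw_{\beta_1}$ on $\{m\le0\}$.

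Choose $p$ with $\beta/\gamma<p<\min(2,2d/\gamma^2)$, and put $x=\int_{\ell U}(|e_\gamma|+|\psi|)(h^+)\,d\mu_\gamma^+$. For $m(U,h)\le0$,
$$\mathbb E[x^p\,|\,\xi]\le C|U|^2e^{p(\gamma-|b|)m(U,h)+6\xi_U}.$$

If $S$ is a single block $B$, the integrand in (5.4) equals
$$\int_{B\cap D_{n+1}}(e_\gamma-\psi)(h^+)\,d\mu^+_\gamma+O(x^p).$$
By (6.1), the means of these integrals add up to $\sigma\mathcal LP(e_\gamma-\psi)$.

If $|S|\ge2$, bound the product of two factors $J$ by $Cx^p$. Among the blocks that do not touch these two, use independence as before. The conditional mean of the term is then at most $C2^{|S|}\delta^{(|S|-18)_+/4}\mathbb E[x^p|\xi]$. Summing with (5.7) gives the required bound for any $\beta_1\in(\beta,p\gamma)$ and small $b$. ∎

**Proposition 7.3.** *Let $\varepsilon$ be real and sufficiently small, depending on $\gamma$. Define $\gamma'<\gamma_c$ by $Q(\gamma')=Q+\varepsilon/\tau$. There is $a>0$ such that, for all real $h$,*
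$$\mathcal Z_0(K_\varepsilon,h)=\mathbb E\exp\Big(-\sigma a\int_De^{\gamma'h}\,dM_{\gamma'}\Big).$$

*Proof.* Let $P_\varepsilon$ and $\lambda_\varepsilon$ be defined with $Q(\gamma')$ in place of $Q$. Lemma 6.1 and (6.1) apply to $T^0_\varepsilon$. Since $\lambda(\beta)<0$, iterating (6.2) gives $q<1$ such that, for all small $\varepsilon$,
$$(T_\varepsilon^0)^jw_\beta\le Cq^jw_\beta.\tag{7.1}$$

*Step 1: the form of $K_\varepsilon$ at low heights.* We have $\mathcal R_\varepsilon0=K^\psi$ with $\psi=e^{-\gamma\varepsilon}e_\gamma$. By Lemma 7.2, it equals $\sigma(1-T^0_\varepsilon)\mathcal Le_\gamma+o_\beta(1)$ as $\varepsilon\to0$. Proposition 5.2(c) and the fixed point equation give
$$(1-T^0_\varepsilon)(K_\varepsilon-\sigma\mathcal Le_\gamma)=o_\beta(1).$$
By (7.1), $1-T_\varepsilon^0$ has a uniformly bounded inverse on $\mathcal B^1_\beta$. Therefore
$$K_\varepsilon=\sigma\mathcal Le_\gamma+H+o_\beta(1),\qquad T^0_\varepsilon H=H,\qquad H\in\mathcal B^1_\alpha+\mathcal B^1_\gamma+\mathcal B^1_\beta.$$

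Iterating Lemma 6.1 gives $H=\mathcal L\phi_j+\mathcal E^jH$ for some functions $\phi_j$, and the last term tends to zero. Evaluation at constant $h$ shows that $\phi_j$ converges locally uniformly. Thus $H=\mathcal L\phi$, where $P_\varepsilon\phi=\phi$ and $|\phi|\le C(|e_\alpha|+|e_\beta|)$.

A solution of such a convolution equation is an exponential polynomial [29, §11.2]. Its exponents are zeros of the symbol $1-\ell^{\lambda_\varepsilon(z)}$ in $\alpha\le\operatorname{Re}z\le\beta$, and its degrees are less than their multiplicities. By the choice of $\theta$, and because $2d/\gamma'>\gamma_c>\beta$, the only such zero is the simple zero $\gamma'$. So $\phi=-\sigma ae_{\gamma'}$ for a real $a$, and
$$K_\varepsilon=\sigma\mathcal L(e_\gamma-ae_{\gamma'})+o_\beta(1).\tag{7.2}$$
Evaluation at $h=0$ shows that $a\to1$.

*Step 2: an explicit activity close to $K_\varepsilon$.* Now put
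$$\psi(c)=ae^{\gamma'(c-\varepsilon)}(1+e^c)^{\gamma-\gamma'}.$$
This function has the form required in Lemma 7.2, and
$$|\psi(c)-ae^{\gamma'(c-\varepsilon)}|\le o(1)\,|e_\beta(c)|.\tag{7.3}$$
Since $P_\varepsilon e_{\gamma'}=e_{\gamma'}$, Lemma 7.2 shows that $K^\psi$ also satisfies (7.2). Hence $K^\psi-K_\varepsilon$ tends to zero in $\mathcal B_0$ and in $\mathcal B^1_\beta$. By Proposition 5.2(b), $\mathcal R_\varepsilon K^\psi-K_\varepsilon$ tends to zero in $\widehat{\mathcal B}_\beta$.

*Step 3: its orbit converges to $K_\varepsilon$.* By (7.1), $\|T^jK\|_\beta\le Cq^j\|K\|_\beta$. By Lemma 6.2,
$$\|TK\|_0\le\tfrac14\|K\|_0+C\|K\|_\beta.$$
So $T$ has spectral radius less than one on $\widehat{\mathcal B}_\beta$, and is a strict contraction in an equivalent norm. By Proposition 5.2(b), the same holds for the derivative of $\mathcal R_\varepsilon$ at $K$ whenever $|\varepsilon|+\|K\|_0$ is small. For fixed small $\varepsilon$, it follows that $\mathcal R_\varepsilon^jK^\psi-K_\varepsilon\to0$ in $\widehat{\mathcal B}_\beta$.

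Put $h_j=(h+X^*_{j\tau})(\cdot/\ell^j)-jQ(\gamma')\tau$. By (5.5) and Lemma 5.1,
$$\mathcal Z_0(K_\varepsilon,h)=\lim_{j\to\infty}\mathbb E\exp\Big(-\int_{D_j}\psi(h_j+\varepsilon)\,d\tilde\mu\Big),\tag{7.4}$$
where $\tilde\mu$ is a copy of $\mu_\gamma$ independent of $h_j$.

*Step 4: the limit.* Lemma 4.3(b), with $\ell^j$ in place of $\ell$, gives
$$\sum_{B\cap D_j\ne\emptyset}\mathbb Ee^{\beta m(B,h_j)}\le C_h\,\ell^{j\lambda_\varepsilon(\beta)}\to0.\tag{7.5}$$
By (7.3) and (7.5), we may replace the integrand in (7.4) by $ae^{\gamma'h_j}$.

We may then replace $\tilde\mu$ by its mean $\sigma\,dx$. To see this, split the blocks into $2^d$ classes of non-touching blocks. Given $h_j$, the centred integrals within one class are independent. The von Bahr–Esseen inequality bounds the moment of order $\beta/\gamma'$ of their sum by a constant times (7.5). It applies because $1<\beta/\gamma'<\min(2,2d/\gamma^2)$.

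Finally,
$$\int_{D_j}e^{\gamma'h_j}dx=\int_De^{\gamma'h+\gamma'X^*_{j\tau}-\gamma'^2j\tau/2}dx\longrightarrow\int_De^{\gamma'h}dM_{\gamma'}$$
almost surely. Bounded convergence in (7.4) completes the proof. ∎

**Proof of Theorem 3.1.** Put
$$\Phi(\varepsilon,h)=\mathbb E\,\mathcal Z_0(K_\varepsilon,h+R).$$
By Proposition 7.1 and (4.9), $\Phi$ is holomorphic for $|\varepsilon|<r_1$ and $|\operatorname{Im}h|<1/4$, and
$$|\Phi(\varepsilon,h)|\le C\exp\big(2\kappa[h]^2_{\Lambda_0}\big).\tag{7.6}$$
The constants are uniform in $\gamma$.

For real constants $c$ we have $\Phi(0,c)=\mathbb E\exp(-e^{\gamma c}\int_De^{\gamma R}d\mu_\gamma)$. The integrals are tight in $(0,\infty)$ as $\gamma$ varies. So at the solution $c(0)$ of $\Phi(0,c)=1/2$, the derivative in $c$ is bounded away from zero, uniformly in $\gamma$. By (7.6) and the implicit function theorem, the equation $\Phi(\varepsilon,c(\varepsilon))=1/2$ has a holomorphic solution with $|c(\varepsilon)-c(0)|<1/8$ on a disc of uniform radius $r_2$. The solution is real for real $\varepsilon$. Define
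$$\mathcal F\big(Q(\gamma)+\varepsilon/\tau,h\big)=\Phi\big(\varepsilon,h+c(\varepsilon)\big),\qquad|\varepsilon|<r_2,\quad|\operatorname{Im}h|<1/8.\tag{7.7}$$
For real $h$ and small real $\varepsilon$, this equals $F_{\gamma'}(h)$, by Proposition 7.3, Lemma 4.1 and the choice of $c_{\gamma'}$.

First apply this with every $\gamma_0<\gamma_c$. It shows that $F_\gamma(h)$ is a real-analytic function of $Q\in(\gamma_c,\infty)$. By the identity theorem, each function (7.7) agrees with it on the whole intersection of its disc with $(\gamma_c,\infty)$. In particular, these functions agree where their discs overlap.

Now take $\gamma_0=\gamma_c$. Since $r_2/\tau$ does not depend on $\gamma$, we can choose $\gamma$ with $Q(\gamma)-\gamma_c<r_2/\tau$. Its disc contains the endpoint $\gamma_c$. By (2.2), the value of $\mathcal F(\cdot,h)$ there is $F_{\gamma_c}(h)$. The union of all the discs is the required set $\mathcal O$. ∎

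**Proof of Corollary 3.2.** Conditioning on $Z_\gamma$ gives
$$\mathbb E[f(q_\gamma);\,p_\gamma\in dy]=\varrho(Q(\gamma),y)\,dy,\qquad\varrho(Q,y)=-\partial_t\mathcal F(Q,-y+tf)\big|_{t=0}.$$
Fix $Q_0\ge\gamma_c$. The bound (7.6) is unchanged when a real constant is added to $h$. By Cauchy's estimate, $\varrho(\cdot,y)$ is therefore holomorphic on a disc around $Q_0$ and bounded there, uniformly in $y\in\mathbb R$.

For real $Q\ge Q_0$ in this disc, we also have $|\varrho(Q,y)|\le Ce^{-c|y|}$. This follows from $xe^{-x}\le\min(x^{1/2},x^{-1/2})$ and Lemma 4.2.

Slit the disc along $[Q_0,\infty)$. Near $Q_0$, the harmonic measure of the slit is at least $1/2$. The two-constants theorem gives $|\varrho(Q,y)|\le Ce^{-c|y|/2}$ in a complex neighbourhood of $Q_0$. Hence $\int y^k\varrho(Q,y)\,dy$ is holomorphic there. This proves the first assertion, and the case $k=0$ is the averaged Gibbs measure.

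Finally, $\gamma p_\gamma$ is the sum of $\log(c_\gamma Z_\gamma(D))$ and an independent standard Gumbel variable. For $k\ge2$, the $k$-th cumulant of the latter is $(k-1)!\,\zeta(k)$. Since cumulants are polynomials in the moments, the last assertion follows. ∎
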